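\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\def\Z{{\mathbb Z}}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\F{{\cal F}}
\def\G{{\cal G}}
\def\K{{\cal K}}
\def\R{{\cal R}}
\def\Pt{{\sf Pt}}
\def\WPt{{\sf WPt}}
\def\FRC{{\sf FRC}}
\def\WRC{{\sf WRC}}
\def\Ber{{\sf Ber}}
\def\Aut{{\rm Aut}}
\def\eps{\varepsilon}
\def\I#1{{\bf 1}_{\{#1\}}}

\title{Bernoullicity without amenability\\ in random-cluster and Potts models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The wired Potts model is shown to be isomorphic to an i.i.d.\ process at every
temperature and on every Cayley graph, amenable or not. The same is proved for
the free and wired random-cluster measures with $q\ge1$, and on quasi-transitive
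graphs under a freeness condition.
\end{abstract}

\section{Introduction}

The ferromagnetic {\bf Potts model} on a graph $G=(V,E)$ is a random coloring of
$V$ with $q$ colors, in which each edge whose endpoints disagree is penalized by
a factor $e^{-2\beta}$. Two colors give the Ising model. On an infinite graph,
fixing the color $r$ outside a finite set and letting the set grow produces the
wired Gibbs measure $\WPt^G_{q,\beta,r}$. We ask whether this measure is
{\bf Bernoulli}, that is, whether an equivariant and invertible recoding turns it
into an i.i.d.\ process.

H\"aggstr\"om, Jonasson and Lyons \cite{HJL} used the {\bf random-cluster model}
to show that the wired measure is a factor of an i.i.d.\ process on every graph.
On amenable Cayley graphs they deduced Bernoullicity from the theory of Ornstein
and Weiss \cite{OW}. That deduction is not available in general: every infinite
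group with property (T) has a factor of a Bernoulli shift that is not Bernoulli
\cite{Po,PS}. Much has since been learned about factor maps \cite{HS,NSZ,OAI} and
entropy \cite{Al,AP} for these models. Isomorphisms with Bernoulli shifts of
nonamenable groups, however, have remained scarce; see the survey of Bowen
\cite{Bo20} and the algebraic examples of Lind and Schmidt \cite{LS}. As far as
we know, the Ising model on a nonabelian free group was not known to be Bernoulli
for any $\beta>0$.

This paper removes the amenability assumption. Section \ref{sect:prelim} collects
the tools, and the argument then has two parts.
\begin{itemize}
\item
In Section \ref{sect:seq}, we give a {\bf sequential construction} of the largest
state of a monotone system. It shows that such a state becomes Bernoulli when
multiplied by an i.i.d.\ process of arbitrarily small entropy.
\item
In Section \ref{sect:Bern}, we get rid of the extra process and prove
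{\bf Bernoullicity} of $\WPt^G_{q,\beta,r}$ for all $q$ and $\beta$ on every
Cayley graph (Theorem \ref{thm:main}). The result covers the quasi-transitive
setting of \cite{HJL} too, with neither amenability nor unimodularity, as well as
the random-cluster measures.
\end{itemize}
Section \ref{sect:remarks} identifies the Bernoulli shift for nonamenable sofic
groups, shows that the one remaining hypothesis cannot be dropped, and states an
open problem.

\section{Preliminaries}\label{sect:prelim}

We first fix terminology for graphs and invariant fields, and then turn to
monotonicity and the two models. For the latter topics, see \cite{GHM,Gr}.

\subsection{Graphs and groups}

Unless we say otherwise, $G$ is infinite, connected and locally finite, and
$\Gamma$ is a closed subgroup of $\Aut(G)$ with finitely many orbits on $V$. The
main example is a Cayley graph of $\Gamma$. Balls and spheres are written
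$B_k(v)$ and $S_k(v)$, and $G\setminus A$ is the subgraph induced by
$V\setminus A$.

Choose a representative of each orbit, and let $\bar v$ be the one in $\Gamma v$.
Let $|\Gamma_v|$ be the left Haar measure of the stabilizer of $v$. The
{\bf root} $\rho$ is a random representative, independent of everything else,
with $\P(\rho=o)$ proportional to $1/|\Gamma_o|$. The mass-transport principle
\cite[Section 8.2]{LP} says that for every diagonally invariant $f\ge0$,
\begin{equation}\label{eq:mtp}
\E\sum_v f(\rho,v)=\E\sum_v f(v,\rho)\,|\Gamma_v|/|\Gamma_{\bar v}|\,.
\end{equation}
The group is {\bf unimodular} if $|\Gamma_v|=|\Gamma_{\bar v}|$ for all $v$.

Consider sequences $(Q_n,Q_n')_{n\ge1}$ of pairs of distinct finite subsets of
$V$ such that each vertex lies in $Q_n\cup Q_n'$ for only finitely many $n$. We
call $\Gamma$ {\bf separating} if there is a countable collection of such
sequences with the following property: for each $\gamma\ne1$, one of the
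sequences has $\gamma Q_n=Q_n'$ for all $n$.

A group acting on its Cayley graph is separating: use one sequence of singletons
for each $\gamma$. So is any group satisfying the condition of \cite{HJL} that
\begin{equation}\label{eq:spheres}
S_n(x)\ne S_n(y)\ \mbox{ for infinitely many $n$, whenever }
y\in\Gamma x\setminus\{x\}\,.
\end{equation}
Distinct finite sets have distinct edge boundaries. Hence a separating group is
also separating when viewed as a group of automorphisms of the line graph of $G$.

\subsection{Invariant fields}

A {\bf field} is a family $Z=(Z_v)_{v\in V}$ of random variables with values in a
standard Borel space. The fields in any one argument have a $\Gamma$-invariant
joint law, and all constructions are equivariant. We identify a field with the
$\sigma$-field it generates, modulo null sets. We write $\cong$ for equivariant
measure-theoretic isomorphism and $\times$ for independent products. A field is
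{\bf Bernoulli} if it is isomorphic to an i.i.d.\ field with finitely many values.

Let $\Ber(h)$ denote an i.i.d.\ field whose marginal is countable and has Shannon
entropy $h<\infty$. Such a field is mixing, so its product with an ergodic field
is ergodic. We write $\varphi$ for the binary entropy function. Entropies such as
$H(Z_\rho\mid\F)$ are understood to be conditional on $\rho$ as well.

A {\bf base} is an ergodic field $\F$ whose stabilizer in $\Gamma$ is a.s.\
trivial. Since vertex stabilizers are compact, the $\Gamma$-orbits of pairs
(configuration, vertex) form a standard Borel space, which we embed in $[0,1)$.
The image $U_v$ of the pair $(\F,v)$ is the {\bf label} of $v$. The labels of a
base are a.s.\ distinct. The value at $v$ of any $\F$-measurable field is a Borel
function of $U_v$.

We use the following case of Thouvenot's relative isomorphism theorem \cite{Th};
see also \cite{Ki}.
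\begin{quote}
Let $(P_n,Z_n)_{n\in\Z}$ be stationary, ergodic and finite-valued, and let the
$Z_n$ be conditionally independent given $P$. Then there is an i.i.d.\ process
$Y$, independent of $P$, such that $(P,Z)$ and $(P,Y)$ are stationary codings of
each other.
\end{quote}
By Ornstein's theorem \cite{Or}, the marginal of $Y$ can be any finite or
countable probability vector of entropy $H(Z_0\mid P)$. The next lemma transfers
this statement to $\Gamma$. The idea of coding along the orbits of a
transformation in the full group is borrowed from the isomorphism theory of
Bernoulli shifts over general groups \cite{Bo12,Se}.

\begin{lem}\label{lem:indep}
Let $\F$ be a base, and let $Z$ be a finite-valued field whose coordinates are
conditionally independent given $\F$. For every probability vector of entropy
$h:=H(Z_\rho\mid\F)$, there is an i.i.d.\ field $Y$ with this marginal that is
independent of $\F$ and satisfies $\F\vee Y=\F\vee Z$.
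\end{lem}

\begin{proof}
We may assume that $h>0$. Let $m$ be the law of $U_\rho$, and let $\R$ be the
countable Borel equivalence relation whose classes are the sets
$\{U_v: v\in V\}$. It is ergodic, and nonsingular by (\ref{eq:mtp}). Partial
bijections within $\R$ correspond to equivariant $\F$-measurable partial
bijections of $V$. Write $\kappa(U_v)$ for the law of $Z_v$ given $\F$.

Suppose that $\Gamma$ is unimodular. Then $\R$ preserves $m$ and has infinite
classes, so its full group contains an ergodic transformation $T$
\cite[Theorem 3.5]{Ke}. By Dye's theorem \cite{Dy}, we may take $T$ isomorphic to
an irrational rotation, so that it has a finite generator. Define the bijection
$\tau$ of $V$ by $U_{\tau v}=TU_v$.

Given $U_\rho$, the variables $Z_{\tau^n\rho}$ are independent with laws
$\kappa(T^nU_\rho)$. Thus $(T^nU_\rho,Z_{\tau^n\rho})_{n\in\Z}$ is stationary and
ergodic. Let $g$ be the coding function given by Thouvenot's theorem, and put
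$Y_v:=g\bigl(U_v,(Z_{\tau^nv})_{n\in\Z}\bigr)$. Given $\F$, the field $Y$ is
i.i.d.\ along each $\tau$-orbit, and different orbits are independent. The
inverse coding recovers $Z$ from $\F$ and $Y$.

Suppose now that $\Gamma$ is not unimodular. Take $u,v$ in one orbit with
$|\Gamma_u|\ne|\Gamma_v|$. If $\R$ preserved a measure $f\,dm$ with
$0<f<\infty$, then by (\ref{eq:mtp}) the ratio $f(U_u)/f(U_v)$ would a.s.\ equal
a constant other than $1$. This is impossible, since $f(U_u)$ and $f(U_v)$ have
the same law. So $\R$ is of type III. Hence $m$ has no atoms, and any two sets of
positive measure are related by a partial bijection within $\R$, modulo null sets
\cite{FM}.

Choose $\delta>0$ and a partition $D_1,D_2,\ldots$ of the label space into sets
of positive measure such that $\max\kappa\le1-\delta$ on $D_j$ for all $j\ge2$.
There are equivariant $\F$-measurable bijections
$\tau_j:V\to\{v: U_v\in D_j\}$. Given $\F$, the sequences
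$(Z_{\tau_jv})_{j\ge1}$, $v\in V$, are independent and have atomless laws.
Encode these sequences as real numbers and apply their conditional distribution
functions. This gives an i.i.d.\ uniform field, independent of $\F$, which
together with $\F$ generates $\F\vee Z$. The same argument applies to an
independent i.i.d.\ field with the prescribed marginal. Composing the two
isomorphisms gives $Y$.
\end{proof}

In particular, when $\F$ is a base, the isomorphism class of $\F\times\Ber(h)$
does not depend on the choice of marginal, and
$\F\times\Ber(h+h')\cong\F\times\Ber(h)\times\Ber(h')$.

\subsection{Monotonic measures}

For a law $\mu$ on binary configurations, abbreviate
$\mu(X_v=1\mid X_T=x_T)$ to $\mu(v\mid x_T)$. A strictly positive measure on a
finite cube is {\bf monotonic} if $\mu(v\mid x_T)$ is increasing in $x$ for all
$T$ and all $v\notin T$. It suffices to check this when $T$ consists of all sites
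other than $v$, and monotonic measures are positively associated
\cite[Theorem 2.24]{Gr}.

Let $W\subseteq V$. For each finite $\Lambda\subset V$, let $\mu_\Lambda$ be a
monotonic measure on $\{0,1\}^{\Lambda\cap W}$. A law $\mu$ on $\{0,1\}^W$ is
{\bf maximal} for this family if, for all $v\in W$,
\begin{itemize}
\item[(M1)] $\mu(v\mid X_T)\le\mu_\Lambda(v\mid X_{T\cap\Lambda})$ holds
$\mu$-a.s.\ for all $\Lambda\ni v$ and all finite $T\subset W\setminus\{v\}$;
\item[(M2)] $\mu(X_v=1)=\inf_{\Lambda\ni v}\mu_\Lambda(X_v=1)$.
\end{itemize}
Martingale convergence extends (M1) to infinite $T$.

Here is the basic example. Suppose that for $\Lambda\subset\Lambda'$, the measure
$\mu_\Lambda$ is $\mu_{\Lambda'}$ conditioned on $X\equiv1$ off $\Lambda$. Then
monotonicity shows that the weak limit of the $\mu_\Lambda$ is maximal.

A binary field $X$ is {\bf maximal given $\F$} if it vanishes off an
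$\F$-measurable set $W$, and its conditional law on $W$ is a.s.\ maximal for a
family that is an equivariant function of $\F$. We write $X_S$ both for the
restriction of $X$ to $S$ and for its extension by $0$.

\begin{lem}\label{lem:cond}
Let $X$ be maximal given $\F$, and let $S\subseteq W$ be an equivariant
$\F$-measurable set. Then $X_S$ is maximal given $\F$, and $X_{W\setminus S}$ is
maximal given $\F\vee X_S$.
\end{lem}

\begin{proof}
Condition on $\F$. Use the marginals of the $\mu_\Lambda$ in the first case, and
the measures $\mu_\Lambda(\,\cdot\mid X_{S\cap\Lambda})$ in the second. Only (M2)
in the second case needs proof.

By (M1), we have $\inf_\Lambda\mu_\Lambda(v\mid X_{S\cap\Lambda})\ge\mu(v\mid X_S)$.
Sampling one site at a time and using (M1) shows that $\mu_\Lambda$
stochastically dominates $\mu$ on $S\cap\Lambda$. Hence the $\mu$-mean of
$\mu_\Lambda(v\mid X_{S\cap\Lambda})$ is at most $\mu_\Lambda(X_v=1)$. By (M2),
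the two sides of the inequality have the same mean, so they are equal a.s.
\end{proof}

\subsection{The random-cluster and Potts models}\label{subsect:models}

In this subsection, $G$ is any locally finite graph. On a finite graph, the
random-cluster measure with parameters $p\in(0,1)$ and $q\ge1$ gives an edge
configuration the weight
$(p/(1-p))^{\#\text{open edges}}\,q^{\#\text{clusters}}$. It is monotonic, and it
increases stochastically when edges are added or vertices are identified.

On an infinite graph, declare all edges outside a finite set open, and count only
finite clusters. As the set grows, these measures converge to $\WRC^G_{p,q}$.
Declaring the outside edges closed leads to $\FRC^G_{p,q}$. Both limits are
instances of the basic example above, with the edges as sites. The symbol $1$
means open for $\WRC$ and closed for $\FRC$.

Let $q\ge2$ be an integer and put $p:=1-e^{-2\beta}$. For finite
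$\Lambda\subset V$, let $\Pt_\Lambda$ be the Potts measure with color $r$ fixed
off $\Lambda$. Let $\phi_\Lambda$ be the random-cluster measure on the edges
meeting $\Lambda$, with all vertices outside $\Lambda$ identified.

In the Edwards--Sokal coupling \cite{ES}, one samples from $\phi_\Lambda$, gives
color $r$ to the boundary cluster, and colors the other clusters uniformly and
independently. The coloring has law $\Pt_\Lambda$. Given the coloring, the
monochromatic edges are open independently with probability $p$, and all others
are closed. As $\Lambda\uparrow V$, the measures $\Pt_\Lambda$ converge to
$\WPt^G_{q,\beta,r}$.

For a fixed vertex $x\in\Lambda$, put
\[
\theta_\Lambda(G,q):=\phi_\Lambda(x\leftrightarrow V\setminus\Lambda)\,,
\]
and let this be $0$ for a subgraph that does not contain $x$. It decreases when
$\Lambda$ grows and when vertices are deleted from $G$. We need the standard
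uniqueness criterion \cite{ACCN,GHM}: if $\theta_\Lambda(G,q)\to0$ as
$\Lambda\uparrow V$ for every $x$, then the $q$-state Potts model on $G$ has only
one Gibbs measure.

\section{A sequential construction}\label{sect:seq}

Let $\F\subseteq\G$ be bases. Say that $\G$ is {\bf nearly Bernoulli over} $\F$
if for every $\eps>0$ there are $a\le\eps$ and $b<\infty$ with
\[
\G\times\Ber(a)\cong\F\times\Ber(b)\,.
\]
This relation is transitive. We shall show that adjoining a maximal field to a
base gives a nearly Bernoulli extension.

The field is sampled site by site in an invariant order. Invariant orders are
familiar from the entropy formulas of \cite{Al,AP} and the finitary codings of
\cite{HS}. Recovering a spin system from its innovations is also the strategy of
\cite{NSZ}. What is new here is that we approximate the field by a sequence of
threshold queries, and then decompose the field of answers in two different ways.

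\begin{prop}\label{prop:seq}
Let $X$ be maximal given a base $\F$. Then $\F\vee X$ is a base, and it is nearly
Bernoulli over $\F$. More precisely, let $U$ be any $\F$-measurable field of
distinct numbers in $[0,1)$, write $u\prec v$ if $U_u<U_v$, and put
\[
\pi_v:=\P\bigl(X_v=1\bigm|\F,\ (X_u)_{u\prec v}\bigr)\,,\qquad
h:=\E\,\varphi(\pi_\rho)\,.
\]
For every $\eps>0$, there is $a\le\eps$ with
$(\F\vee X)\times\Ber(a)\cong\F\times\Ber(a+h)$.
\end{prop}

\begin{proof}
{\it Step 1: innovations.}
Let $R$ be an i.i.d.\ uniform field on $[0,1]$, independent of $\F\vee X$, and put
\[
\xi_v:=\begin{cases}
\pi_vR_v&\text{if }X_v=1,\\
\pi_v+(1-\pi_v)R_v&\text{if }X_v=0.
\end{cases}
\]
Then $X_v=\I{\xi_v\le\pi_v}$ a.s. Given $\F$ and $(X_u,R_u)_{u\prec v}$, the
variable $\xi_v$ is uniform on $[0,1]$, while all $\xi_u$ with $u\prec v$ are
determined. Listing any finite set of sites in the order $\prec$ therefore gives
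the first of the following two facts. The second is immediate from the definition.
\begin{itemize}
\item[(i)] Given $\F$, the $\xi_v$ are independent and uniform on $[0,1]$.
\item[(ii)] Given $\F\vee X$, the $\xi_v$ are independent, and $\xi_v$ is uniform
on $[0,\pi_v]$ or on $[\pi_v,1]$, according as $X_v=1$ or $X_v=0$.
\end{itemize}

{\it Step 2: approximation from above.}
For $x\in\{0,1\}^V$, let $p_v(x):=0$ if $v\notin W$, and otherwise let
\[
p_v(x):=\inf_{\Lambda\ni v}\mu_\Lambda\bigl(v\bigm|x_{\{u\in\Lambda\cap W:\,u\prec v\}}\bigr)\,.
\]
This is increasing in $x$, and $\pi_v\le p_v(X)$ by (M1).

At {\bf level} $n$, divide $V$ into $2^n$ {\bf layers} according to the value of
$\ell_n(v):=\lfloor2^nU_v\rfloor$. Define a field $X^n$ one layer at a time by
\begin{equation}\label{eq:layers}
X^n_v:=\I{\xi_v\le p_v(X^{n,v})}\,,\qquad\text{where}\quad
X^{n,v}_u:=\begin{cases}X^n_u&\text{if }\ell_n(u)<\ell_n(v),\\
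1&\text{otherwise.}\end{cases}
\end{equation}
Induction on the layers gives $X\le X^n$: if this holds on the layers before that
of $v$, then $X\le X^{n,v}$, whence $\pi_v\le p_v(X^{n,v})$. Also,
$\ell_n(u)<\ell_n(v)$ implies $\ell_{n+1}(u)<\ell_{n+1}(v)$. So induction on the
layers of level $n+1$ gives $X^{n+1}\le X^n$. Let $X^\infty\ge X$ be the limit.

Fix a finite $\Lambda$. Going through $\Lambda\cap W$ in the order $\prec$, define
\[
X^\Lambda_v:=\I{\xi_v\le\mu_\Lambda(v\mid X^\Lambda_{\{u\in\Lambda\cap W:\,u\prec v\}})}\,.
\]
By (i), the law of $X^\Lambda$ given $\F$ is $\mu_\Lambda$. For all large $n$, the
sites of $\Lambda$ lie in distinct layers, and then induction along $\prec$ gives
$X^n\le X^\Lambda$ on $\Lambda\cap W$. Thus
$\P(X_v^\infty=1\mid\F)\le\mu_\Lambda(X_v=1)$ for all $\Lambda\ni v$. By (M2), we
conclude that $X^\infty=X$ a.s.

In particular, $\F\vee X\subseteq\F\vee\xi$. The latter is ergodic by (i), so
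$\F\vee X$ is a base, as is every field between $\F$ and $\F\vee\xi$.

\medskip
{\it Step 3: two decompositions.}
Since $\delta_n:=\P(X^n_\rho\ne X_\rho)\to0$, we can choose $n_1<n_2<\cdots$ with
$\sum_j\varphi(\delta_{n_j})\le\eps$. Put
\[
{\cal H}:=\F\vee X^{n_1}\vee X^{n_2}\vee\cdots\,.
\]
By Step 2, $X$ is ${\cal H}$-measurable.

List the layers of level $n_1$ in order, then those of level $n_2$, and so on. If
the $s$th entry is a layer of level $n_j$, let $Z^s$ equal $X^{n_j}$ on that layer
and $0$ elsewhere. By (\ref{eq:layers}),
\[
Z^s_v=\I{\xi_v\le t^s_v}\,,
\]
where the field $t^s$ is determined by $\F,Z^1,\ldots,Z^{s-1}$.

Now let $\K_0$ be {\em either} $\F$ {\em or} $\F\vee X$, and put
$\K_s:=\K_{s-1}\vee Z^s$. In both cases, $\K_s$ increases to ${\cal H}$. We claim
that, given $\K_s$, the $\xi_v$ are independent and uniform on intervals $J^s_v$.
For $s=0$, this is (i) or (ii). To pass from $s-1$ to $s$, we condition a product
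measure on one function of each coordinate. This leaves a product measure, and
cuts the interval $J^{s-1}_v$ at $t^s_v$. The claim follows.

Consequently the coordinates of $Z^s$ are independent given $\K_{s-1}$, and
\[
h_s:=H(Z^s_\rho\mid\K_{s-1})=\E\log\bigl(|J^{s-1}_\rho|/|J^s_\rho|\bigr)\,.
\]
Lemma \ref{lem:indep} gives $\K_s=\K_{s-1}\vee Y^s$, where $Y^s$ is i.i.d.\ with
entropy $h_s$ and is independent of $\K_{s-1}$. Hence $Y_v:=(Y^s_v)_{s\ge1}$
defines an i.i.d.\ field, independent of $\K_0$, with ${\cal H}=\K_0\vee Y$. If
$\sum_sh_s<\infty$, then by Borel--Cantelli all but finitely many $Y^s_v$ take
their most likely value, so the marginal of $Y$ is countable. In that case,
\begin{equation}\label{eq:tower}
{\cal H}\cong\K_0\times\Ber\Bigl(\sum_sh_s\Bigr)\,.
\end{equation}

Take first $\K_0=\F\vee X$. The layers of level $n_j$ form an $\F$-measurable
partition of $V$. So the sum of $h_s$ over these layers is at most
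$H(X^{n_j}_\rho\mid\K_0)\le\varphi(\delta_{n_j})$. Thus $a:=\sum_sh_s\le\eps$.
Let $J_v$ be the limit of the intervals $J_v^s$. Since
$\E[-\log|J^0_\rho|]=h$, telescoping gives $\E[-\log|J_\rho|]=a+h$.

Take next $\K_0=\F$. By martingale convergence, the limiting interval is the
support of the law of $\xi_v$ given ${\cal H}$, so it is the same $J_v$ as before.
This time $|J^0_v|=1$, and so $\sum_sh_s=a+h$. The two instances of
(\ref{eq:tower}) prove the proposition.
\end{proof}

\section{Bernoullicity}\label{sect:Bern}

\begin{thm}\label{thm:main}
Let $G$ be a Cayley graph of any infinite finitely generated group $\Gamma$. More
generally, let $G$ be any infinite, connected, locally finite graph with a closed,
quasi-transitive, separating group $\Gamma$ of automorphisms.
\begin{itemize}
\item[\rm(i)] For all $q\in\{2,3,\ldots\}$, $r\in\{1,\ldots,q\}$ and $\beta\ge0$,
the measure $\WPt^G_{q,\beta,r}$ is $\Gamma$-equivariantly isomorphic to a
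finite-valued i.i.d.\ process on $V$.
\item[\rm(ii)] For all $p\in[0,1]$ and real $q\ge1$, each of $\FRC^G_{p,q}$ and
$\WRC^G_{p,q}$ is $\Gamma$-equivariantly isomorphic to a finite-valued i.i.d.\
process on $E$.
\end{itemize}
\end{thm}

For amenable Cayley graphs, part (i) is Theorem 4.1 of \cite{HJL}. That theorem
also treats amenable graphs satisfying (\ref{eq:spheres}). For nondiscrete
$\Gamma$, its conclusion is that the measure is a free factor of a Poisson process
on $\Gamma$, while here we obtain an isomorphism with a process on the vertices.

The proof has two ingredients besides Proposition \ref{prop:seq}. The first
absorbs the factor $\Ber(a)$. The second reduces the Potts model, which is not
monotone for $q\ge3$, to a succession of maximal fields.

For the first, consider a binary field $X$ with a distinguished symbol, and call
the sites that carry the other symbol {\bf defects}. We use two conditions.
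\begin{itemize}
\item[(C1)] There is $\delta>0$ such that
$\P(X_v=1\mid X_{V\setminus\{v\}})\in[\delta,1-\delta]$ a.s.\ for all $v$.
\item[(C2)] For each finite $\Lambda$, on the event that the outer vertex boundary
of $\Lambda$ has no defect, the law of $X_\Lambda$ given $X_{V\setminus\Lambda}$
is a nonrandom measure $\nu_\Lambda$.
\end{itemize}
Let $M$ be the set of vertices $v$ such that $v$ is the only defect in $B_3(v)$.
The next lemma adapts the freeness argument of \cite{HJL}.

\begin{lem}\label{lem:free}
If $\Gamma$ is separating and {\rm(C1)} holds, then a.s.\ no $\gamma\ne1$
preserves $M$.
\end{lem}

\begin{proof}
It suffices to show, for each of the countably many sequences $(Q_n,Q_n')$, that
a.s.\ one of the equalities $|M\cap Q_n|=|M\cap Q_n'|$ fails. Pass to a
subsequence along which the sets $Q_n\cup Q_n'$ are at mutual distance greater
than $6$, and pick $z_n\in Q_n\triangle Q_n'$.

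Condition on $X$ off $B_3(z_n)$. This decides all the equalities but the $n$th.
Fill the ball either with no defect, or with a single defect at $z_n$. The two
resulting sets $M$ differ exactly in $z_n$, so one of them violates the $n$th
equality. By (C1), both fillings have conditional probability bounded below,
uniformly in $n$.
\end{proof}

To absorb $\Ber(a)$, we split a Bernoulli factor off $X$ by erasing
interchangeable local patterns, as in classical marker arguments. We then run the
sequential construction without looking at some of those patterns. The entropy
left unused pays for both the base and $\Ber(a)$.

\begin{prop}\label{prop:absorb}
Let $\Gamma$ be separating. If a binary field $X$ is maximal given the trivial
$\sigma$-field and satisfies {\rm(C1)} and {\rm(C2)}, then $X$ is Bernoulli.
\end{prop}

\begin{proof}
Let $\Omega$ be an i.i.d.\ binary field, independent of $X$, whose entropy $e>0$
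will be chosen later. It is a base by Lemma \ref{lem:free}, and $X$ is maximal
given $\Omega$. In particular, $X$ is ergodic by Proposition \ref{prop:seq}.

\medskip
{\it Cells.}
Fix a vertex $o$ and $k\ge2$ such that $|B_k(o)|>|B_1(v)|$ for all $v$. Let $N$
consist of the defects and their neighbors. A {\bf cell} is a connected component
of $N$ of the form $B_k(u)$ with $u\in\Gamma o$. Such a ball $C=B_k(u)$ is a cell
if and only if both of the following hold:
\begin{itemize}
\item $C$ is {\bf sealed}: there is no defect in $B_{k+2}(u)\setminus C$;
\item its content $X_C$ is {\bf admissible}: the defects in $C$ and their
neighbors form exactly the set $C$.
\end{itemize}
There are at least two admissible contents, with defect sets $B_{k-1}(u)$ and
$B_{k-1}(u)\setminus\{u\}$. By (C1), the ball $B_k(o)$ is a cell with positive
probability. Also, $\nu_C$ conditioned on admissibility has entropy $H_0>0$, which
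is the same for all these balls.

Let $X'$ be $X$ with every site of every cell replaced by a symbol $*$. It
determines the cells and $N$. It also determines $M$, which is the set of defects
that are alone in their component of $N$; these components are too small to be
cells. So $X'$ is a base by Lemma \ref{lem:free}.

Replacing the contents of finitely many cells by other admissible contents changes
neither $N$ nor $X'$. Hence by (C2), given $X'$, the contents of the cells are
independent, with laws $\nu_C$ conditioned on admissibility. Let each cell be
represented by its vertex of least $X'$-label. Record the content at that vertex,
listing the sites in the order of their labels. Lemma \ref{lem:indep} gives
\begin{equation}\label{eq:split}
X\cong X'\times\Ber(c)\,,\qquad c:=H_0\,\P(\rho\mbox{ represents a cell})\,.
\end{equation}

{\it Hidden cells.}
Let $D$ be an equivariant $\Omega$-measurable subset of $\Gamma o$ that is maximal
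subject to having mutual distances greater than $2k+2$. To construct it, color
each vertex by the shortest binary prefix of its $\Omega$-label that it shares
with no other vertex within distance $2k+2$. Then select greedily, one color at a
time. Maximality gives $\P(o\in D)\ge1/|B_{2k+2}(o)|$.

Call a cell {\bf hidden} if it equals $B_k(u)$ for some $u\in D$, and put
\[
c':=H_0\,\P(\rho\mbox{ represents a hidden cell})\le c\,.
\]
With probability at least $\P(B_k(o)\mbox{ is a cell})/|B_{2k+2}(o)|$, some vertex
of $B_k(o)$ represents a hidden cell. Therefore $c'\ge c_0$ for a constant $c_0>0$
that {\em does not depend on $e$}. We now fix $e<c_0/2$.

Let $\G$ be generated by $\Omega$, by $X'$, and by the contents of the cells that
are not hidden. Lemma \ref{lem:indep}, applied over the base $X'\vee\Omega$, gives
\begin{equation}\label{eq:visible}
\G\cong X'\times\Omega\times\Ber(c-c')\,.
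\end{equation}
On the other hand, $\G$ is obtained from $\Omega$ in three stages.
\begin{enumerate}
\item Reveal $X$ outside the balls $B_k(u)$, $u\in D$. This tells us which of
these balls are sealed.
\item Reveal $X$ in those of the balls that are not sealed.
\item For each sealed ball, reveal whether its content is admissible, and reveal
the content if it is not.
\end{enumerate}
Indeed, at the end we know the hidden cells and $X$ outside them, and given
$\Omega$ this is equivalent to knowing $X'$ and the other contents.

The first two stages are nearly Bernoulli extensions, by Lemma \ref{lem:cond} and
Proposition \ref{prop:seq}. After them, the contents of the sealed balls are
conditionally independent by (C2). So Lemma \ref{lem:indep} applies to the third
stage, with the data recorded at the centers $u\in D$. By transitivity, there are
$a<c_0/2$ and $b<\infty$ with
\begin{equation}\label{eq:nearly}
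\G\times\Ber(a)\cong\Omega\times\Ber(b)\,.
\end{equation}

{\it Conclusion.}
Put $d:=c'-e-a>0$. Since $X'$ is a base, we may split the factor $\Ber(c)$ in
(\ref{eq:split}) as we please. Using (\ref{eq:visible}) and (\ref{eq:nearly}), we
get
\begin{align*}
X&\cong X'\times\Omega\times\Ber(c-c')\times\Ber(a)\times\Ber(d)\\
&\cong\G\times\Ber(a)\times\Ber(d)\ \cong\ \Omega\times\Ber(b+d)\,.
\end{align*}
Since $\Omega$ is a base, the last marginal may be taken to be finite.
\end{proof}

We turn to the Potts model. In the next two lemmas, $G$ is any locally finite
graph, $\beta>0$, and $A$ is the set of vertices of color $r$. The first lemma is
due to Chayes \cite{Ch}; see also \cite{Ha}. We include its short proof.

\begin{lem}\label{lem:Chayes}
Under $\Pt_\Lambda$, the law of ${\bf 1}_A$ on $\Lambda$ is monotonic. Hence its
law under $\WPt^G_{q,\beta,r}$ is maximal.
\end{lem}

\begin{proof}
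For finite $L\subset V$, let $Z(L)$ be the sum of
$\exp(2\beta\,\#\text{monochromatic edges})$ over the $(q-1)$-colorings $\sigma$
of the graph induced by $L$. Given $A\setminus\{v\}$, the odds that $v\in A$ are
\[
e^{2\beta j}Z(L)/Z(L\cup\{v\})\,,
\]
where $L:=\Lambda\setminus(A\cup\{v\})$ and $j$ is the number of neighbors of $v$
in $A$. So it suffices to show that $Z(L\cup\{v\})/Z(L)$ increases with $L$.

Adding $v$ as an isolated vertex multiplies $Z$ by $q-1$. Each edge $[v,y]$ added
after that multiplies it by $1+(e^{2\beta}-1)\P(\sigma_v=\sigma_y)$, computed in
the current graph. This factor is at least $1$. By the Edwards--Sokal coupling, it
increases with the current graph.
\end{proof}

Once $A$ is known, the other colors form a Potts model on $G\setminus A$. To
continue the argument, we need this model to be in its wired state. In fact, it
has only one state.

\begin{lem}\label{lem:unique}
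Let $q\ge3$. Under $\WPt^G_{q,\beta,r}$, the $(q-1)$-state Potts model on
$G\setminus A$ at inverse temperature $\beta$ a.s.\ has a unique Gibbs measure.
The conditional law of the remaining colors given $A$ is therefore
$\WPt^{G\setminus A}_{q-1,\beta,r'}$, for any $r'\ne r$.
\end{lem}

\begin{proof}
The conditional law is a Gibbs measure on $G\setminus A$, so only uniqueness needs
proof. Fix $x$ and a finite $\Lambda\ni x$.

We first show that for the Potts measure with free boundary on a finite induced
subgraph $H$,
\begin{equation}\label{eq:finite}
\E\,\theta_\Lambda(H\setminus A,q-1)\le\theta_\Lambda(H,q)\,.
\end{equation}
Let $T$ be the set of vertices of $H$ outside $\Lambda$. Put
$f(A):=\theta_\Lambda(H\setminus A,q-1)$, and let $g(A)$ be the conditional
probability, given $A$, that all of $T$ has color $r'$.

Condition on $T$ having color $r'$. The Edwards--Sokal edges then join $x$ to $T$
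with probability $\theta_\Lambda(H,q)$. If we condition on $A$ as well, this
probability becomes $f(A)$. Hence
\[
\theta_\Lambda(H,q)=\E[f(A)g(A)]/\E[g(A)]\,.
\]
The function $f$ is decreasing in $A$. So is $g$: it vanishes if $A$ meets $T$,
and otherwise it is the mean of $(q-1)^{-\#\text{clusters meeting }T}$ under the
random-cluster measure on $H\setminus A$ with parameter $q-1$. By Lemma
\ref{lem:Chayes}, applied to $H$ with no boundary, $A$ is positively associated.
This gives (\ref{eq:finite}).

Next, let $\Lambda'\supset\Lambda$ be finite, and let $\omega$ have law
$\phi_{\Lambda'}$. Let $K$ be the set of vertices joined to $V\setminus\Lambda'$
in $\omega$, including $V\setminus\Lambda'$ itself. We claim that
\begin{equation}\label{eq:explore}
\theta_{\Lambda'}(G,q)+\E\,\theta_\Lambda(G\setminus K,q)\le\theta_\Lambda(G,q)\,.
\end{equation}
Let $\omega^+$ follow the random-cluster measure on the same edges, but with all
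of $V\setminus\Lambda$ identified. Reveal edges one at a time, always choosing an
edge with an endpoint already joined to $V\setminus\Lambda'$ in $\omega$. Use one
uniform variable to sample the edge in both configurations. By monotonicity,
$\omega\le\omega^+$ on the revealed edges.

The procedure stops when just the edges of $G\setminus K$ are left. If $x\in K$,
then $x$ is joined to $V\setminus\Lambda$ in $\omega^+$. Otherwise, the
conditional law of $\omega^+$ on the remaining edges dominates the random-cluster
measure on $G\setminus K$ with only the vertices outside $\Lambda$ identified. So
$x$ is joined to $V\setminus\Lambda$ in $\omega^+$ with conditional probability at
least $\theta_\Lambda(G\setminus K,q)$. This proves (\ref{eq:explore}).

Now color $\omega$ to obtain $\Pt_{\Lambda'}$. Given $K$, we have $K\subseteq A$,
and the colors on the finite graph $G\setminus K$ follow the Potts measure with
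free boundary. Combining (\ref{eq:finite}) and (\ref{eq:explore}), we get
\[
\E\,\theta_\Lambda(G\setminus A,q-1)\le\theta_\Lambda(G,q)-\theta_{\Lambda'}(G,q)
\]
under $\Pt_{\Lambda'}$. The integrand depends on finitely many colors, so we may
let $\Lambda'\uparrow V$. Then let $\Lambda\uparrow V$. The right-hand side tends
to $0$, so under $\WPt^G_{q,\beta,r}$ we have
$\theta_\Lambda(G\setminus A,q-1)\downarrow0$ a.s. As $x$ was arbitrary, the
criterion of Section \ref{subsect:models} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The cases $\beta=0$ and $p\in\{0,1\}$ are trivial, and we exclude them.

For (ii), work on the line graph and take the open edges as the defects. Both
measures are maximal, as noted in Section \ref{subsect:models}. Condition (C1)
holds because single-edge conditional probabilities lie between $p/(p+q(1-p))$ and
$p$. Condition (C2) holds because a finite set of edges surrounded by closed edges
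carries its own random-cluster measure. Both properties pass from finite volume to
the limit. Proposition \ref{prop:absorb} now applies.

For (i), let $\sigma$ be the coloring, take $r=1$, and let $A_j$ be the set of
vertices of color $j$. The field $\F_1:={\bf 1}_{A_1}$ is maximal by Lemma
\ref{lem:Chayes}. With the vertices outside $A_1$ as defects, it satisfies (C1)
and (C2) by the Markov property of $\sigma$. So $\F_1$ is Bernoulli by Proposition
\ref{prop:absorb}, and it is a base by Lemma \ref{lem:free}. This settles the case
$q=2$.

Let $q\ge3$, and let $I$ be the set of isolated vertices of $G\setminus A_1$. For
$1\le j\le q-2$, put
\[
G_j:=G\setminus(I\cup A_1\cup\cdots\cup A_j)\,,\qquad
\F_{j+1}:=\F_j\vee{\bf 1}_{A_{j+1}\setminus I}\,.
\]
By repeated use of Lemma \ref{lem:unique}, the law of $\sigma$ on $G_j$ given
$\F_j$ is the wired $(q-j)$-state Potts measure with boundary color $j+1$. By
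Lemma \ref{lem:Chayes}, the field ${\bf 1}_{A_{j+1}\setminus I}$ is therefore
maximal given $\F_j$. Proposition \ref{prop:seq} shows that $\F_{q-1}$ is a base
and is nearly Bernoulli over $\F_1$.

Given $\F_{q-1}$, only the colors on $I$ remain unknown, and they are independent
and uniform on $\{2,\ldots,q\}$. By Lemma \ref{lem:indep},
\[
\sigma\cong\F_{q-1}\times\Ber(c)\,,\qquad c:=\P(\rho\in I)\log(q-1)>0\,.
\]
Choose $a\le c$ and $b$ with $\F_{q-1}\times\Ber(a)\cong\F_1\times\Ber(b)$. Then
$\sigma\cong\F_1\times\Ber(b+c-a)$, which is Bernoulli.
\end{proof}

\section{Further remarks}\label{sect:remarks}

\subsection{The entropy}

Let $G$ be a Cayley graph of a nonamenable sofic group. All nontrivial Bernoulli
shifts of a nonamenable group factor onto each other \cite{Bo19}. So we can
realize an i.i.d.\ uniform field $U$ as a factor of an i.i.d.\ binary field
$\Omega$ that is independent of $\sigma$. Applying Proposition \ref{prop:seq} to
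$A_1,\ldots,A_{q-1}$ in turn gives
$\sigma\times\Omega\times\Ber(a)\cong\Omega\times\Ber(a+h)$, where
\[
h=\sum_{j=1}^{q-1}H\bigl(\I{\sigma_o=j}\bigm|U,\ A_1,\ldots,A_{j-1},\
A_j\cap\{u:U_u<U_o\}\bigr)\,.
\]
For sofic groups, the entropy of the marginal is an isomorphism invariant of
Bernoulli shifts \cite{Bo10}. Hence the i.i.d.\ process in Theorem
\ref{thm:main}(i) has entropy $h$, and $h$ is the sofic entropy of the wired Potts
measure for every sofic approximation. For $q=2$, this is the random-order formula
of \cite{Al,AP}, now for the plus state at every temperature.

\subsection{The hypothesis on the group}

The assumption that $\Gamma$ is separating cannot simply be omitted. Let
$V=\Z\times\{1,2\}$, join all pairs of vertices on consecutive levels, and let
$\Gamma=\Aut(G)$. Let $a_n$ indicate that the automorphism exchanging the two
vertices of level $n$ fixes the configuration. The law of $(a_n)$ is an
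isomorphism invariant, and for an i.i.d.\ field the $a_n$ are independent.

For the Ising model, summing over the spins gives $(a_n)$ the weight
$\prod_n(\cosh4\beta)^{a_na_{n+1}}$. This is not a product measure when $\beta>0$,
so the model is not Bernoulli.

\subsection{An open problem}

Our method does not apply to the free Potts measure when it differs from the wired
one, since its color classes are then not maximal. On the regular tree of degree
$d\ge3$, the free Ising measure equals the wired one for
$\tanh\beta\le(d-1)^{-1}$, so it is Bernoulli in that range. It is a factor of an
i.i.d.\ process exactly when $\tanh\beta\le(d-1)^{-1/2}$; see the recent preprint
\cite{OAI}, which extends \cite{NSZ}.

\begin{quest}
Is the free Ising measure on the regular tree of degree $d$ Bernoulli when
$(d-1)^{-1}<\tanh\beta\le(d-1)^{-1/2}$?
\end{quest}

\end{document}
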